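# Logarithmic-Time Suffix Arrays and Suffix Trees in Attractor-Bounded Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Indexes for highly repetitive strings aim to provide the functionality of a suffix tree in space close to the compressed size of the string. Existing solutions either (i) take a logarithmic factor more space than the run-length Burrows–Wheeler transform (RLBWT), which can itself be much larger than other compressed forms of the string, or (ii) spend $O(\log^{4+\epsilon} n)$ time on one suffix array query, where $n$ is the length of the string. We prove that the suffix array and the LCP array of every string are jointly encoded by a grammar of size $O(\gamma\log n)$, where $\gamma$ is the size of a smallest string attractor. From this grammar we obtain *$\gamma$-SA*, an index of $O(\gamma\log n)$ words. It supports access to the suffix array, its inverse and the LCP array, as well as suffix tree navigation, in $O(\log n)$ time. With $O(\gamma\log^{1+\epsilon}n)$ words, suffix array and LCP queries take optimal $O(\log n/\log\log n)$ time.

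**Keywords:** lossless data compression, suffix array, Burrows–Wheeler transform, string attractor, highly repetitive text collections

## 1 Introduction

*Highly repetitive strings*, such as collections of genomes or revisions of documents, are often too large to be processed unless they stay compressed. Widely used formats include LZ77, grammars, and the *run-length Burrows–Wheeler transform* (RLBWT). The RLBWT takes $O(r)$ words, where $r$ is the number of equal-letter runs in the BWT. Nishimoto, Kanda, and Tabei [17] showed how to construct it within that space in $O(n+r\log r)$ time.

Much of the interest in the RLBWT comes from its role as a compressed substitute for the suffix array and the suffix tree. This role has a cost. Access to the suffix array in logarithmic time takes $O(r\log(n/r))$ words [9]. Access to the string itself takes only $O(\gamma\log(n/\gamma))$ words [15], where $\gamma$ is the size of a smallest string attractor. Up to a constant factor, $\gamma$ is at most $r$, at most the LZ77 size $z$, and at most the size of every grammar for the string [15]. It was not known whether suffix arrays can have logarithmic query time in comparable space.

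**Contribution.** We show that they can. We introduce the *mismatch string*, which encodes the suffix array together with the LCP array, and prove that it always has a grammar of size $O(\gamma\log n)$ (Theorem 9). This bound cannot be improved in general. The resulting index, *$\gamma$-SA*, takes $O(\gamma\log n)$ words. It answers suffix array, inverse suffix array, LCP, and suffix tree queries in $O(\log n)$ time (Theorem 11). Whenever $\gamma\le n^{1-\Omega(1)}$, these are the bounds of [15] for plain access to the string.

The suffix array is assembled in $O(\log n)$ scales, each described by $O(\gamma)$ points on grids. A general point set would cost an extra logarithmic factor at every scale. We avoid this loss in two steps.

1. A convex program assigns a *price* to each attractor position at each scale, and all prices sum to $O(\gamma\log n)$.
2. A grid can be expensive only if the attractor positions near it have high prices.

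## 2 Related work

**Table 1.** Suffix array representations for highly repetitive strings. Here $\sigma$ is the alphabet size, $\epsilon>0$ is any constant, and $\delta$ is the substring complexity, which satisfies $\delta\le\gamma=O(\delta\log n)$ [16].

| Method | Space (words) | SA time | ISA time |
|---|---|---|---|
| Fully functional r-index [9] | $O(r\log(n/r))$ | $O(\log(n/r))$ | $O(\log(n/r))$ |
| Its fastest variant [9, 14] | $O(\delta\log^{4+\epsilon}n)$ | $O(\log n/\log\log n)$ | $O(\log n/\log\log n)$ |
| $\delta$-SA [13] | $O(\delta\log\frac{n\log\sigma}{\delta\log n})$ | $O(\log^{4+\epsilon}n)$ | $O(\log^{4+\epsilon}n)$ |
| $\gamma$-SA (this paper) | $O(\gamma\log n)$ | $O(\log n)$ | $O(\log n)$ |
| Fast $\gamma$-SA (this paper) | $O(\gamma\log^{1+\epsilon}n)$ | $O(\log n/\log\log n)$ | $O(\log n)$ |

Earlier representations follow two approaches, summarized in Table 1. The first goes through the BWT. Gagie, Navarro, and Prezza [9] showed that the differences of consecutive suffix array and LCP entries inherit the repetitions of the BWT, and they built a suffix tree of $O(r\log(n/r))$ words. Kempa and Kociumaka [12] proved $r=O(\delta\log^2 n)$, which bounds that space by $O(\gamma\log^3 n)$.

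For $r\le n^{1-\Omega(1)}$, our space bound is never asymptotically larger than that of [9], and it can be smaller by a factor $\Theta(\log n)$. An example is a binary de Bruijn sequence of length $\sqrt n$ padded with a new letter. It has $r=\Theta(\sqrt n)$ and $\gamma=O(\sqrt n/\log n)$ (see [2]).

The second approach avoids the BWT. The $\delta$-SA of Kempa and Kociumaka [13] narrows a suffix array interval scale by scale, using range queries on the contexts of synchronizing positions [11]. Its space bound is at most ours, but its queries are slower. The same authors proved that suffix array, inverse suffix array, and LCP queries need $\Omega(\log n/\log\log n)$ time in $O(\delta\operatorname{polylog}n)$ space [14].

We take three ideas from [11, 13]: the scale-by-scale refinement, the random synchronization, and the ordering of periodic suffixes by exponent. Our convex program has the form that defines graph entropy [4]. Our coarsening of grids is related to recursive grids in range searching [1]. The prices, and the grammar bound obtained from them, are new to our knowledge.

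Section 3 fixes notation. Section 4 introduces the mismatch string. Section 5 introduces markers and bounds the cost of processing them. Section 6 assembles the index and analyzes it.

## 3 Preliminaries

**Basic notation.** Let $T[1..n]$, $n\ge2$, be a string whose last letter $\#$ is the smallest letter and occurs nowhere else. We set $T[i]=\#$ for $i\notin[1,n]$ and write $T[i..j)=T[i]\cdots T[j-1]$. An occurrence of a string is identified with its starting position. Logarithms have base 2. We use a word RAM with $\Theta(\log n)$-bit words.

**Periods.** The shortest period of $X$ is $\mathsf{per}(X)$. A string of length $\ell$ is *periodic* if its shortest period is at most $\ell/3$. An *$\ell$-run* is an interval of $T$ of length at least $\ell$ whose shortest period is at most $\ell/3$ and which cannot be extended with that period.

By the periodicity lemma [6], a string with periods $p,q$ and length at least $p+q$ has period $\gcd(p,q)$. Hence distinct $\ell$-runs share fewer than $2\ell/3$ positions, and an interval of length $O(\ell)$ meets $O(1)$ of them. A *Lyndon word* is a string strictly smaller than its other rotations.

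**Suffix arrays and attractors.** The suffix array $\mathsf{SA}$ lists $[1,n]$ in the lexicographic order of the suffixes starting there. Its inverse is $\mathsf{ISA}$. For $i\ge2$, $\mathsf{LCP}[i]$ is the length of the longest common prefix of the suffixes at $\mathsf{SA}[i-1]$ and $\mathsf{SA}[i]$.

A *string attractor* [15] is a set of positions such that every nonempty substring of $T[1..n]$ has an occurrence covering one of them. Let $\Gamma$ be a smallest attractor together with $1$ and $n$. This changes its size by at most two, so we write $\gamma=|\Gamma|$. Every string with an occurrence meeting $[1,n]$ has an occurrence covering a position of $\Gamma$.

**Grammars.** A *straight-line program* (SLP) is a context-free grammar with binary rules that generates exactly one string. An SLP of size $g$ for a string of length $n$ can be transformed into one of size $O(g)$ and depth $O(\log n)$ [10].

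## 4 Mismatch string

Let $i,j\in[1,n]$ be distinct, and let $h$ be the length of the longest common prefix of their suffixes. Define $\mathsf{mis}(i,j)=(i+h,j+h)$. If $S\subseteq[1,n]$ consists of $i_1,\dots,i_k$ in suffix order, define the string of pairs
$$\langle S\rangle=\mathsf{mis}(i_1,i_2)\,\mathsf{mis}(i_2,i_3)\cdots\mathsf{mis}(i_{k-1},i_k).$$
The *mismatch string* is $M[2..n]=\langle[1,n]\rangle$. Writing $M[i]=(\alpha_i,\beta_i)$, we have
$$\mathsf{SA}[1]=n,\qquad \mathsf{SA}[i]=\mathsf{SA}[i-1]+\beta_i-\alpha_i,\qquad \mathsf{LCP}[i]=\alpha_i-\mathsf{SA}[i-1].\tag{1}$$
For example, $T=abab\#$ has $\mathsf{SA}=5,3,1,4,2$ and $M=(5,3)(5,3)(1,4)(5,3)$.

A *derivation* builds subsets of $[1,n]$ from singletons by two operations.

- **Shift.** Suppose the suffixes in $S$ share a prefix of length $h$. If one of $S$ and $S+h$ is derived, the other is derived for free.
- **Union.** Suppose $S_1$ and $S_2$ are derived and all suffixes in $S_1$ precede those in $S_2$. Then $S_1\cup S_2$ is derived at unit cost.

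A derived set can be reused, and empty sets are ignored.

**Lemma 1.** *If $[1,n]$ has a derivation of cost $g$, then $M$ has an SLP of size $O(g)$.*

*Proof.* A shift preserves the order and the mismatch positions, so $\langle S+h\rangle=\langle S\rangle$. For a union, $\langle S_1\cup S_2\rangle$ consists of $\langle S_1\rangle$, one pair, and $\langle S_2\rangle$. ∎

## 5 Markers

A *scale* is a power of two $\ell$ with $4\le\ell\le n$. For each scale, choose a uniformly random order of the strings of length $\ell$. A *marker* of scale $\ell$ consists of a $\#$-free string $A$, called its *core*, and a nonempty set $O$ of occurrences of $A$. There are three types.

1. $|A|=2\ell$, no length-$\ell$ substring of $A$ is periodic, and the first of these substrings in the random order is a prefix or a suffix of $A$. The set $O$ contains all occurrences of $A$.
2. $|A|=\ell+1$, and exactly one of its two length-$\ell$ substrings is periodic. The set $O$ contains all occurrences of $A$.
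3. $A=P^m$, where $P$ is a Lyndon word, $m\ge16$ is a power of two, and $\ell\le|A|<2\ell$. One marker takes the occurrences followed by a length-$|P|$ string smaller than $P$. Another takes those followed by a larger one.

We also use a *root*, which has $\ell=1$, an empty core, and $O=[1,n]$. In every case, $O$ occupies an interval of the suffix array.

For $s\in O$, the *extension* $\mathsf{ext}(s)$ is the shortest string starting at $s$ that ends with one of the following:

- (a) the letter $\#$;
- (b) the core of a marker of type 1 or 2 and scale $4\ell$;
- (c) $P^{16}$ for a Lyndon word $P$ with $|P|>\ell/3$.

**Lemma 2.** *For a marker or the root, $|\mathsf{ext}(s)|\le24\ell$. Every occurrence of $\mathsf{ext}(s)$ starting in $[1,n]$ belongs to $O$ and has the same extension.*

*Proof.* The string $T[s..s+4\ell)$ determines membership in $O$ and has no period at most $\ell/3$. This is immediate except for type 3. There, the string contains $P^m$ and the letter that breaks the period $|P|$. A period at most $\ell/3$ would be a multiple of $|P|$ by the periodicity lemma, and would exclude that break.

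The length bound is clear if $T[s..s+24\ell)$ contains $\#$. Otherwise, consider its substrings of length $4\ell$.

- If some are periodic and some are not, two consecutive ones form a core of type 2.
- If none is periodic, take the first in the random order. It can be extended by $4\ell$ letters on at least one side within $T[s..s+24\ell)$. This gives a core of type 1.
- If all are periodic, they lie in one $4\ell$-run. Its period $p$ satisfies $\ell/3<p\le4\ell/3$. Since $17p\le24\ell$, the string contains $P^{16}$ for a Lyndon word of length $p$.

Finally, an extension ending with $\#$ has only one occurrence starting in $[1,n]$. Every other extension is longer than $4\ell$, so it determines membership in $O$. ∎

The positions of $O$ with the same extension form a *column*. By Lemma 2, the columns cut $O$ into consecutive suffix array intervals.

**Lemma 3.** *Fix a position $x$, a scale $\ell$, and a constant $c$. Summed over all markers of scale $\ell$, the expected number of $s\in O$ with $|s-x|\le c\ell$ is $O(1)$.*

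*Proof.* If a string of length $2\ell$ has no periodic substring of length $\ell$, then it has more than $\ell/3$ distinct substrings of that length. A given position therefore starts a core of type 1 with probability at most $6/\ell$.

An occurrence of type 2 is determined by an $\ell$-run and one of its ends. An occurrence of type 3, together with its marker, is determined by the $\ell$-run containing it. Only $O(1)$ such runs are near $x$. ∎

**Targets.** Give the letters binary codes of equal length. A *pattern* is a bit string $V$. A position $s$ *matches* $V$ if the code of the text ending at $s-1$ ends with $V$. We measure $|V|$ in letters, rounded up, and write $VX$ for $V$ followed by the code of a string $X$. Using bits makes the tries below binary.

Let $\mathsf{pos}(V)$ be the set of positions matching $V$. We will derive the following *targets*.

- For a marker of scale $\ell$: all sets $O\cap\mathsf{pos}(V)$ with $|V|\le24\ell$.
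- For a $\#$-free Lyndon word $P$: all sets $\mathsf{pos}(VP^{16})$ with $|V|\le144|P|$.

An *input* of a marker is the intersection of one of its targets with one of its columns. The inputs of the root are its columns.

**Lemma 4.** *Every nonempty input at scale $\ell$ is a singleton, a shift of a target of a marker of scale $4\ell$, or a shift of a target of a Lyndon word longer than $\ell/3$.*

*Proof.* The input consists of all occurrences of an extension $R$ that match a pattern $V$. In case (a), it is a singleton. In case (b), write $R=R'A'$ for the core $A'$. Shifting by $|R'|$ gives the target with pattern $VR'$. In case (c), write $R=R'P^{16}$. Shifting by $|R|$ gives $\mathsf{pos}(VR'P^{16})$. In both cases $|VR'|\le48\ell$, which is within the allowed length. ∎

### 5.1 Prices of attractor positions

A *left fan* at scale $\ell$ is a set $F$ of pairs $(x,s)$ with $x\in\Gamma$ and $x-s\ge\ell/2$ such that:

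- all strings $T[s..x)$ are prefixes of one string $Z$ with $|Z|\le32\ell$;
- the strings $T[s-32\ell..s)$ are distinct for distinct pairs.

A *right fan* is a left fan of the reversed string. Thus the members of a fan share a long piece of text on one side of their attractor positions, and then all diverge. The next lemma limits how often this can happen over all scales.

**Lemma 5.** *There are prices $a_\ell(x)\ge0$, depending only on $T$ and $\Gamma$, such that*

1. *$\sum_{(x,s)\in F}2^{-a_\ell(x)}=O(1)$ for every left or right fan $F$ at scale $\ell$;*
2. *$\sum_\ell\sum_{x\in\Gamma}a_\ell(x)=O(\gamma\log n)$.*

*Proof.* We construct prices for left fans. Adding the prices obtained for the reversed string gives the lemma.

**Weights.** Write $L(x,k)=T[x-k..x)$. For a power of two $k$ and a string $Z$, let $B_k(Z)$ be the set of $x\in\Gamma$ for which $L(x,k)$ occurs in $Z$. Let $w_k:\Gamma\to\mathbb R_{>0}$ maximize $\Phi_k=\sum_x\log w_k(x)$ subject to
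$$\sum_{x\in B_k(Z)}w_k(x)\le1\qquad\text{for all }Z\text{ of length }2k.$$
All weights are at most 1, and the constant weight $1/\gamma$ is feasible. Hence $-\gamma\log\gamma\le\Phi_k\le0$. Covering a longer string by overlapping windows of length $2k$ gives, for every integer $c\ge1$,
$$\sum_{x\in B_k(Z)}w_k(x)\le c\qquad\text{if }|Z|\le ck.\tag{2}$$
The optimality conditions provide multipliers $\mu_Z\ge0$, supported on tight constraints, with $1/w_k(x)=\sum_{Z:\,x\in B_k(Z)}\mu_Z$. Therefore, for every function $f$,
$$\sum_{x\in\Gamma}f(x)=\sum_Z\mu_Z\sum_{x\in B_k(Z)}w_k(x)f(x),\qquad\text{and}\qquad\sum_Z\mu_Z=\gamma.\tag{3}$$
The second identity is the case $f=1$ of the first.

**Prices.** Fix $\ell$, and put $b=\ell/4$ and $H=64\ell$. For $x,y\in\Gamma$, write $y\sqsubseteq x$ if $L(y,H)=L(x-t,H)$ for some $t\in[0,b]$. Define
$$\pi(y)=\frac{\mathsf{per}(L(y,H))}{\mathsf{per}(L(y,b))}\ge1,\qquad 2^{-a_\ell(x)}=\sum_{y\sqsubseteq x}\frac{w_b(y)}{\pi(y)}.$$
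The sum is positive because $x\sqsubseteq x$. It is at most 1 because every $y\sqsubseteq x$ belongs to $B_b(L(x,2b))$.

**Proof of statement 1.** Let $F$ be a left fan with string $Z$. Let $F_y$ consist of the pairs $(x,s)\in F$ with $y\sqsubseteq x$. For each such pair, $L(y,H)$ ends with
$$T[s-32\ell..s)\,Z[1..j]\qquad\text{for some }j=x-t-s\in[b,32\ell].$$
In particular, $y\in B_b(Z)$ if $F_y$ is nonempty. Distinct pairs in $F_y$ have distinct values of $j$, because $j$ and $y$ determine $T[s-32\ell..s)$.

Put $p=\mathsf{per}(L(y,b))$ and $q=\mathsf{per}(L(y,H))$. If $q\le b$, then $Z[1..b]$ and the period $q$ determine $T[s-32\ell..s)$, so $|F_y|\le1$.

Suppose that $q>b$. For two values $j<j'$, the string $Z[1..j]$ is a border of $Z[1..j']$. The latter has period $j'-j$ and ends with $L(y,b)$, so $j'-j\ge p$. Hence $|F_y|\le1+128b/p\le129\pi(y)$.

The bound $|F_y|\le129\pi(y)$ holds in both cases, and (2) gives
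$$\sum_{(x,s)\in F}2^{-a_\ell(x)}=\sum_y|F_y|\frac{w_b(y)}{\pi(y)}\le129\sum_{y\in B_b(Z)}w_b(y)=O(1).$$

**Proof of statement 2.** Put $w'=w_{2H}$. Let $d(x)$ be the least nonnegative integer with $w_b(x)/\pi(x)\ge2^{-d(x)}w'(x)$.

Fix $Z$ of length $4H$. For each $x\in B_{2H}(Z)$, fix an occurrence of $L(x,2H)$ in $Z$, ending at $z_x$. Group these $x$ by the pair $(d(x),\lfloor z_x/b\rfloor)$. There are $O(1)$ groups for each value of $d$.

Sort a group by $z_x$. If $y$ precedes or equals $x$, then $y\sqsubseteq x$. Thus $2^{-a_\ell(x)}$ is at least $2^{-d}$ times the total $w'$-weight of the group up to and including $x$. A group of total weight $Q$ therefore satisfies
$$\sum_x w'(x)a_\ell(x)\le Qd+\int_0^Q\log\frac1u\,du=Qd+Q\log\frac{\mathrm e}{Q}\le Q(2d+2)+2^{-d}.$$
The last step uses $v\log(1/v)\le1$ with $v=2^dQ$. The weights of all groups sum to at most 1. Summing over the groups and applying (3) with $k=2H$ yields
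$$\sum_x a_\ell(x)\le O(\gamma)+2\sum_x d(x).\tag{4}$$

Since $\max\{0,\log v\}\le\log v+1/v$, we have
$$d(x)\le1+\log\pi(x)+\log\frac{w'(x)}{w_b(x)}+\frac{w_b(x)}{w'(x)}.$$
By (3) and (2), the last terms sum to $O(\gamma)$. Consequently,
$$\sum_x d(x)\le O(\gamma)+\sum_x\log\pi(x)+\Phi_{128\ell}-\Phi_{\ell/4}.$$
Both remaining terms telescope over the scales. The values $\log\pi(x)$ sum to at most $8\log(64n)$ for each $x$. The differences of $\Phi$ sum to at most $9\gamma\log\gamma$. Together with (4), this proves statement 2. ∎

### 5.2 Grids of a marker

Fix a marker of scale $\ell$. A *witness* is a pair $(x,s)\in\Gamma\times O$ with $|x-s|\le24\ell$, and its price is $a_\ell(x)$. Let $\nu(t)$ be the number of witnesses with price greater than $t$.

The *context* of $s\in O$ is $T[s-24\ell..s)$. Order the distinct contexts as the leaves of the compacted binary trie of their reversed codes. Contexts with a common suffix are then consecutive.

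An *$m$-grid* partitions the contexts into at most $m$ intervals and the columns into at most $m$ intervals. A cell $(I,J)$ is *occupied* if some $s\in O$ has its context in $I$ and its column in $J$.

**Lemma 6.** *An $m$-grid has no more occupied cells than the marker has witnesses. For every $t\ge0$, it has at most $O(m2^t)+\nu(t)$ occupied cells.*

*Proof.* Take a position $s_0$ in an occupied cell $(I,J)$, and define two strings.

- $X$ is the shortest suffix of the context of $s_0$ such that all contexts ending with $X$ lie in $I$.
- $Y$ is the shortest prefix of $\mathsf{ext}(s_0)$, of length at least $\ell$, all of whose occurrences lie in the columns of $J$. It exists by Lemma 2.

Choose an occurrence of $XY$ covering some $x\in\Gamma$, and let $s$ be the start of $Y$ in it. Then $s$ lies in the same cell, and $(x,s)$ is a witness. Distinct cells receive distinct witnesses, which proves the first claim.

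Suppose $x\ge s+\ell/2$. Then $T[s..x)$ is a proper prefix of $Y$. It is either a prefix of the core or, by minimality, has an occurrence outside the columns of $J$. These columns form a suffix array interval. In either case, $T[s..x)$ is therefore a prefix of the first or the last suffix of that interval. Cells with the same $J$ have different contexts, so their witnesses of this kind form at most two left fans.

Suppose $x<s+\ell/2$. The part of the context strictly after $x$ is empty or a proper suffix of $X$. By minimality, it is a suffix of the first or the last context $W$ of $I$. Hence $T[x+1..s+\ell)$ is a suffix of $W\,A[1..\ell]$ of length at least $\ell/2$. Cells with the same $I$ have different columns, and therefore different strings $T[s+\ell..s+33\ell)$. Their witnesses of this kind form at most two right fans.

The chosen witnesses thus form at most $4m$ fans. By Lemma 5, their values $2^{-a_\ell(x)}$ sum to $O(m)$. At most $O(m2^t)$ of them have price at most $t$. ∎

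### 5.3 Derivation of the targets of a marker

We derive the targets by repeatedly coarsening the trie and the columns. Lemma 6 shows that the coarsened instances shrink quickly unless many witnesses have high prices.

**Lemma 7.** *Given its inputs, all targets of a marker of scale $\ell$ can be derived at cost $O\big(\sum(1+a_\ell(x))\big)$, where the sum ranges over its witnesses $(x,s)$. Each union joins sets with disjoint ranges of columns.*

*Proof.* An *instance* consists of a rooted tree with at most two children per node, an assignment of the positions of $O$ to nodes, and a partition of $O$ into consecutive columns. We use the following terms.

- A *point* is a pair of a node and a column containing a position assigned to that node.
- The *size* $N$ is the number of points plus the number of nodes.
- For an interval $J$ of columns, $O(u,J)$ is the set of positions in $J$ assigned to the subtree of $u$.
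- A *gap* of a node, or of a set of nodes, is a maximal interval of columns in which it has no point.

The task of an instance is to derive $O(u,J)$ for every node $u$ and every gap $J$ of $u$, given all sets $O(u,c)$ for single columns $c$.

The initial instance is the trie of contexts, with every position assigned to its leaf. Its given sets are the inputs of the marker. Its size $N_0$ is linear in the number of witnesses by Lemma 6. Solving it gives the targets at internal nodes, whose only gap is the whole range. The targets at leaves cost at most $N_0$ further unions.

For a parameter $K\ge2$ with $N>K$, we reduce an instance to a coarser one in three steps.

**(I) Group columns.** Greedily partition the columns into $O(N/K)$ *blocks*, each consisting of one column or containing at most $K$ points. Build a balanced binary tree over each block of several columns.

Consider an interval $J$ of this tree containing $k$ points. As $u$ varies, the subsets of these points below $u$ form a laminar family. There are therefore fewer than $2k$ distinct nonempty sets $O(u,J)$, and each needs at most one union of sets for the two halves of $J$.

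Deriving all of them costs $O(N\log K)$. Afterwards, any $O(u,J)$ with $J$ inside a block costs $O(\log K)$ unions.

**(II) Group nodes.** Going bottom-up, mark a node whenever the connected unmarked part hanging from it, including itself, has size greater than $K$. Also mark all lowest common ancestors of marked nodes. The *clusters* are the marked nodes and the components of unmarked nodes.

There are $O(N/K)$ clusters. Each unmarked component has size at most $K$ and at most one child outside it. Contracting the clusters and using the blocks as columns gives the coarse instance. Step (I) supplies its given sets. Solve it recursively.

**(III) Recover gaps.** Let $C$ be a cluster with top node $v$. A gap $G$ of $C$ consists of at most two parts of blocks and at most one coarse gap. Thus $O(v,G)$ costs $O(\log K)$ unions. This finishes a cluster consisting of one node.

For any other cluster, call its gaps and the columns of its points *atoms*. For $u\in C$ and a gap $G$ of $C$, the set $O(u,G)$ equals $O(v,G)$ if the outside child lies below $u$. Otherwise it is empty. So the sets for single atoms are available.

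Build a balanced binary tree over the $O(K)$ atoms. For an interval containing $k$ points of $C$, laminarity leaves at most $2(k+1)$ distinct nonempty sets as $u$ ranges over $C$. Derive them as in step (I). Every gap of a node $u\in C$ is an interval of atoms, so it now costs $O(\log K)$ unions.

Over all clusters, this step costs $O(N\log K)$. If $N\le K$, the same procedure solves the instance directly, using one cluster with nothing below it.

**Total cost.** In round $j\ge0$, use $K_j=c\,2^{2^j}$ for a sufficiently large constant $c$. Let $N_j$ be the size in that round. Sizes never increase, so the recursion stops.

The nodes of the next instance partition the original trie into $O(N_j/K_j)$ connected parts. Each cut edge creates at most two boundaries in the order of the leaves. Hence the next instance has no more points than some $O(N_j/K_j)$-grid has occupied cells. Lemma 6 with $t=2^j$ gives
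$$N_{j+1}\le N_j/4+\nu(2^j).$$
The total cost is $O(S)$, where $S=\sum_j2^jN_j$. The recurrence implies
$$S\le N_0+S/2+2\sum_j2^j\nu(2^j).$$
A witness of price $a$ contributes at most $2a$ to the last sum, which proves the bound. ∎

### 5.4 Derivation of the targets of a Lyndon word

The remaining targets describe suffixes that enter a long repetition. We split them by the binary digits of the number of remaining periods.

**Lemma 8.** *The targets of a Lyndon word $P$ can be derived from the targets of markers of scale greater than $8|P|$. The total cost over all $P$ is $O(\gamma\log n)$.*

*Proof.* See Appendix A. ∎

## 6 The $\gamma$-SA index

The construction processes markers and Lyndon words in decreasing order of scale, where a Lyndon word $P$ is given scale $4|P|$. It applies Lemma 7 to each marker and Lemma 8 to each Lyndon word. By Lemmas 4 and 8, everything needed at a step has already been derived. Finally, it joins the columns of the root to obtain $[1,n]$ and converts the derivation into an SLP.

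### 6.1 Space and time complexities

**Space complexity.** The prices are independent of the random orders, so we can sum the costs of the markers in expectation.

**Theorem 9.** *The mismatch string of $T$ has an SLP of size $O(\gamma\log n)$. An SLP of this expected size can be constructed in polynomial time without knowing an attractor.*

*Proof.* By Lemmas 7, 3, and 5, the expected cost of all markers is
$$O\Big(\sum_\ell\sum_{x\in\Gamma}\big(1+a_\ell(x)\big)\Big)=O(\gamma\log n).$$
The Lyndon words cost $O(\gamma\log n)$ by Lemma 8. The root has at most $24\gamma$ columns, because 24 letters determine a column. Lemma 1 gives the SLP.

The construction handles polynomially many explicit subsets of $[1,n]$. The attractor and the prices appear only in the analysis. ∎

The bound is tight for some strings. Suppose that a BWT run starts at $i\ge2$. Then $\mathsf{LCP}[i]$ is the length of the longest common suffix of the texts preceding $\alpha_i$ and $\beta_i$. Among these indices, $M[i]$ therefore determines $i$, so $M$ has at least $r-1$ distinct letters. Binary de Bruijn sequences have $r=\Omega(n)$ and $\gamma=O(n/\log n)$ [2]. Every grammar for their mismatch strings has size $\Omega(\gamma\log n)$.

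**Time complexity.** Suffix array and LCP queries use only the grammar. Inverse queries follow the derivation itself.

**Lemma 10.** *There is a data structure of $O(\gamma\log n)$ words that returns $\mathsf{ISA}[i]$ in $O(\log n)$ time.*

*Proof.* See Appendix B. ∎

**Theorem 11.** *For every string $T$, there is a data structure of $O(\gamma\log n)$ words that supports each of the following in $O(\log n)$ worst-case time:*

1. *access to $T$, $\mathsf{SA}$, $\mathsf{ISA}$, and $\mathsf{LCP}$;*
2. *range minimum and previous/next smaller value queries on $\mathsf{LCP}$, and longest common prefix queries on two suffixes;*
3. *the suffix tree operations parent, first child, next sibling, string depth, lowest common ancestor, and suffix link.*

*For every constant $\epsilon>0$, a data structure of $O(\gamma\log^{1+\epsilon}n)$ words supports access to $\mathsf{SA}$ and $\mathsf{LCP}$ in $O(\log n/\log\log n)$ time.*

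*Proof.* Balance the SLP of Theorem 9 to depth $O(\log n)$ [10]. For a nonterminal generating $M[i..j]$, store its length and the two numbers
$$\sum_{k=i}^{j}(\beta_k-\alpha_k),\qquad\min_{i\le k\le j}\Big(\alpha_k-\sum_{h=i}^{k-1}(\beta_h-\alpha_h)\Big).$$
They depend only on the generated string. By (1), they equal $\mathsf{SA}[j]-\mathsf{SA}[i-1]$ and $\mathsf{SA}[i-1]+\min\mathsf{LCP}[i..j]$.

A top-down traversal starting from $\mathsf{SA}[1]=n$ thus knows $\mathsf{SA}[i-1]$ and the minimum LCP value at each visited node. Access to $\mathsf{SA}$ and $\mathsf{LCP}$, range minima, and searches for the nearest value below a threshold each visit $O(\log n)$ nodes.

Lemma 10 provides $\mathsf{ISA}$. A longest common prefix query uses two inverse queries and one range minimum. To obtain $T[i]$, search for $\mathsf{ISA}[i]$ among the at most $\gamma$ boundaries between first letters. With nodes represented by suffix array intervals, each listed tree operation uses $O(1)$ of these primitives [7].

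For the last claim, expand every rule by $\lceil\epsilon\log\log n\rceil$ levels. Store the prefix sums of lengths and differences over its $O(\log^\epsilon n)$ children. A fusion tree [8] selects a child in constant time, and the depth is $O(\log n/\log\log n)$. ∎

The last query time is optimal by [14], since $\gamma=O(\delta\log n)$.

## 7 Conclusion

The suffix array and the LCP array of every string can be generated together by a grammar of size $O(\gamma\log n)$. This gives suffix array and suffix tree queries in logarithmic time and attractor-bounded space, and in particular in $O(z\log n)$ words.

Two limitations remain. We do not reach $O(r)$ or $O(z)$ words, where fast access even to the string itself is open [5]. Our construction takes polynomial time, and we have not obtained the near-linear time and compressed working space that [17] achieves for the RLBWT.

## A Details for Section 5.4

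### A.1 Proof of Lemma 8

**Derivation.** Fix $P$, and put $p=|P|$. Let $\mathsf{exp}(i)$ be the number of consecutive full copies of $P$ starting at $i$. The *sign* of $i$ is $-$ or $+$ according as the next $p$ letters are smaller or larger than $P$. In suffix order, the positions of sign $-$ come first, by increasing exponent. Those of sign $+$ follow, by decreasing exponent.

For $|V|\le144p$, a height $h\ge0$, and a multiple $j\ge16$ of $2^h$, define
$$G^\pm(h,j,V)=\{i\in\mathsf{pos}(VP^j):\mathsf{exp}(i)<2^h\text{ and }i\text{ has sign }\pm\}.$$
The following identities use only shifts and ordered unions:
$$G^\pm(h,j,V)=G^\pm(h-1,j,V)\cup\big(G^\pm(h-1,j+2^{h-1},V)-2^{h-1}p\big)\quad(h\ge1),$$
$$\mathsf{pos}(VP^{2^h})=G^-(h,2^h,V)\cup\big(\mathsf{pos}(VP^{2^{h+1}})-2^hp\big)\cup G^+(h,2^h,V)\quad(h\ge4).$$
The sets are empty once $2^hp>n$. Equal sets of the same kind and height are derived only once.

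For $G^\pm(0,j,V)$, let $m$ be the largest power of two at most $j$. Shifting back by $mp$ gives the positions matching $VP^{j-m}$ in a marker of type 3 with core $P^m$. Its scale satisfies $\ell>mp/2\ge8p$. The pattern has length at most $144p+mp\le20\ell$, so this set is a target. If a set at height 0 has several descriptions, we use one with the largest $j$.

**Cost at one height.** Consider an occurrence of $P^e$, $e\ge16$, that cannot be extended by a full copy of $P$ on either side. Its *signature* is $(B,e,B')$, where $B$ consists of the preceding $144p$ letters and $B'$ of the following $p$ letters. Let $s_h$ be the number of distinct signatures with $e\ge2^h$. Only these signatures contribute at height $h$, because $j\ge2^h$. We show that there are $O(s_h)$ distinct nonempty sets at that height.

A copy boundary $i$ in such an occurrence matches $VP^j$ exactly when $e-\mathsf{exp}(i)\ge j$ and the code of $BP^{e-\mathsf{exp}(i)-j}$ ends with $V$. For one signature, the last $144p$ letters of these strings take at most 145 values. For any $k$ strings, the subsets ending with a common pattern form a laminar family of size $O(k)$. Hence there are $O(s_h)$ nonempty sets $\mathsf{pos}(VP^{2^h})$.

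Call $j$ *critical* for a signature if $j\le e<j+2^h+144$. Each signature has $O(1)$ critical multiples of $2^h$. If $j$ is not critical for a signature, there are two possibilities:

- $e<j$, and the signature contributes nothing;
- all its boundaries with $\mathsf{exp}(i)<2^h$ match $VP^j$ exactly when $V$ is a suffix of the code of $P^{144}$.

If $j$ is critical for $k\ge1$ signatures, the sets $G^\pm(h,j,V)$ therefore depend only on which of $145k+1$ strings end with $V$. This gives $O(k)$ sets, and $O(s_h)$ over all such $j$. If $j$ is critical for no signature, a nonempty set is determined by its sign and by the signatures with $e\ge j$. This gives $O(s_h)$ more sets.

**Total cost.** Since $s_h=s_4$ for $h\le4$, it suffices to count the triples consisting of $P$, a height $h\ge4$, and a signature with $e\ge2^h$.

Choose an occurrence of $BP^eB'$ covering some $x\in\Gamma$. Let $\ell$ be the largest power of two at most $2^hp$. Then $p<\ell/8$, and this occurrence of $P^e$ lies in an $\ell$-run within distance $O(\ell)$ of $x$. The run and $\ell$ determine $P$, $h$, and the signature. There are $O(1)$ such runs for each pair $(x,\ell)$. The total cost is thus $O(\gamma\log n)$. ∎

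## B Details for Section 6.1

### B.1 Proof of Lemma 10

Since $\mathsf{ISA}[n]=1$, assume $i<n$. Store the derivation as a directed acyclic graph, with the size of every set and the amount of every shift. Treat the root as a marker of scale 1.

Starting from $s=i$ in $[1,n]$, walk down to a singleton. At a shift, update $s$. At a union, enter the part containing $s$, and add the size of the first part to a counter when entering the second. The final counter is $\mathsf{ISA}[i]-1$. We implement this walk in $O(\log n)$ time.

**The walk stays near $i$.** Leaving a marker of scale $\ell$ moves $s$ by at most $24\ell$. Suppose the walk then enters a target $\mathsf{pos}(VP^{16})$ with $\mathsf{exp}(s)=e$, where $p=|P|>\ell/3$.

Unless it stops earlier, it advances by $ep$ and reaches $G^\pm(0,16+e,V)$. The stored description of this set has $j\ge16+e$. The next marker therefore has scale
$$\ell'>\max\{8p,\ (16+e)p/4\},\tag{5}$$
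and the movement since entering the target is at most $6\ell'$.

The scales of successive markers thus at least double. Summing the movements gives $|s-i|\le36\ell$ inside a marker of scale $\ell$.

**Local copies.** We use the following form of the access structure of [15]. For each $x\in\Gamma$ and each power of two $\ell<2n$, cover $[x-130\ell,x+130\ell]$ by $O(1)$ pieces of length $\ell$. Extend each piece meeting $[1,n]$ by $64\ell$ letters on both sides. Store an occurrence of the extended piece that covers an attractor position, together with that position.

Starting with $i$ at the largest $\ell$ and following one pointer per scale, we obtain positions $i_\ell$ in $O(\log n)$ total time. Each $i_\ell$ is within $65\ell$ of a known attractor position. The text within distance $64\ell$ of $i_\ell$ equals that around $i$.

In a perfect hash table, store the column of every pair consisting of a marker and one of its positions within $101\ell$ of $\Gamma$. By Lemma 3, the expected number of entries is $O(\gamma\log n)$. Fix random orders for which both this table and the derivation have that size. Since $24\ell$ letters determine membership and the column, looking up $s-i+i_\ell$ gives the column of $s$ in constant time.

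**Passing through a Lyndon word.** For each $x\in\Gamma$ and scale $\ell$, also store the $O(1)$ $\ell$-runs within distance $130\ell$, with their ends and the signs of their right ends.

On entering a target of $P$, put $s_0=s-16p$, and start with the largest power of two $\ell\le16p$. Then $|s_0-i|\le196p<25\ell$, and $T[s_0..s_0+\ell)$ has period $p$. The run containing the local copy of this interval tells us whether the period continues for $2\ell$ letters. If it does, double $\ell$. Otherwise, it gives the exact end of the period and the sign.

This finds $e=\mathsf{exp}(s)$ and the sign in $O(\log(16+e))$ time. They determine the $O(\log(16+e))$ steps through the identities of Appendix A. By (5), these times telescope to $O(\log n)$ over the whole walk.

**Passing through a marker.** We use the path decomposition of [10] with biased search, as in [3]. For a derived set $v$, let $\rho(v)\le n$ be the number of paths from $[1,n]$ to $v$. Call an edge inside a marker *heavy* if its endpoints have the same pair $(\lfloor\log|v|\rfloor,\lfloor\log\rho(v)\rfloor)$.

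Each node has at most one incoming and one outgoing heavy edge, so the heavy edges form disjoint paths. The first component of the pair never increases along the walk, and the second never decreases. The walk therefore visits $O(\log n)$ heavy paths.

The sets hanging from a heavy path, together with its last set, partition its top set into disjoint column ranges. Store these pieces in a search tree keyed by column and balanced by their sizes. Also store the rank offset, within the top set, of each piece and each node of the path.

If the walk enters the path at $v$, the top set has size less than $2|v|$. Searching for the column of $s$ finds its piece $v'$ in $O(1+\log(|v|/|v'|))$ time. The difference of the stored offsets updates the counter. If $v'$ is the last set of the path, one ordinary step leaves it.

These search times also telescope to $O(\log n)$. All stored structures take $O(\gamma\log n)$ words. ∎
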